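\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Dvoretzky-type theorems of proportional dimension for spaces of finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} An $n$-dimensional normed space of cotype $q$ has almost Euclidean subspaces of dimension of order $n^{2/q}$, and in general no larger ones. We show that nonlinear embeddings reach proportional dimension. (1) If $\alpha<2/q$, the space contains a $(1+\ep)$-bilipschitz image of $(\R^k,|x-y|^\alpha)$ with $k$ of order $n$. For $2/q\le\alpha<1$ one can take $k=n^{2/(\alpha q)-o(1)}$, and this exponent is optimal. (2) The space contains a Euclidean unit ball of dimension of order $n$, up to an additive error $\ep$ in the distances. This property characterizes finite cotype. Both results rest on the fact that a norm of cotype $q$ is H\"older continuous, of any order less than $2/q$, on a convex set of large Gaussian measure.
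\medskip

\noindent{\bf R\'esum\'e.} Nous montrons qu'un espace norm\'e de dimension $n$ et de cotype $q$ contient une image $(1+\ep)$-bilipschitzienne de $(\R^k,|x-y|^\alpha)$, o\`u $k$ est proportionnel \`a $n$ si $\alpha<2/q$, et $k=n^{2/(\alpha q)-o(1)}$ si $2/q\le\alpha<1$. Cet exposant est optimal. L'espace contient aussi, \`a une erreur additive $\ep$ pr\`es, une boule euclidienne de dimension proportionnelle \`a $n$. Cette propri\'et\'e caract\'erise le cotype fini.

\section{Introduction}

Scalars are real throughout, and $|\cdot|$ always denotes a Euclidean norm. For $2\le q<\infty$, the {\it cotype $q$ constant} $C_q(X)$ of a normed space $X$ is the least $M$ such that
\begin{equation}\label{E:Cotype}
\Big(\sum_{i}\|x_i\|^q\Big)^{1/q}\le M\,\E\Big\|\sum_i\epsilon_ix_i\Big\|
\end{equation}
for all finite sequences $(x_i)$ in $X$, where the $\epsilon_i$ are independent random signs.

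Our starting point is the quantitative form of the Dvoretzky Theorem \cite{Dvo61} due to Figiel, Lindenstrauss and Milman.

\begin{theorem}[\cite{FLM77}]\label{T:FLM}
For $2\le q<\infty$, $M\ge1$ and $\ep>0$ there is $c>0$ such that every $n$-dimensional normed space $X$ with $C_q(X)\le M$ contains a subspace $(1+\ep)$-isomorphic to $\ell_2^k$ whenever $k\le cn^{2/q}$.
\end{theorem}

The order $n^{2/q}$ is attained by $\ell_q^n$. Catrina, Ostrovska and Ostrovskii \cite{COO22} use the name {\it Dvoretzky-type theorem} for results which find Hilbert space structures, not necessarily linear ones, in general Banach spaces. We ask how large the dimension of a nonlinear Euclidean structure can be.

A map $\Phi$ from a metric space $(\mathcal M,d)$ into $X$ is an {\it $L$-bilipschitz embedding} if, for some $a>0$,
\[a\,d(x,y)\le\|\Phi x-\Phi y\|\le La\,d(x,y)\qquad(x,y\in\mathcal M).\]
For $0<\alpha<1$, the {\it $\alpha$-snowflake} of $(\mathcal M,d)$ is the metric space $(\mathcal M,d^\alpha)$.

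A bilipschitz embedding of $\ell_2^k$ into $X$ can be differentiated, so it gives nothing beyond Theorem \ref{T:FLM}. Our main result is that snowflakes behave differently.

\begin{theorem}\label{T:Main}
Let $2\le q<\infty$, $M\ge1$ and $\ep>0$. Let $\alpha\in(0,1)$ and $\beta\in(0,1]$ satisfy $\alpha\beta<2/q$. There is $c=c(q,M,\ep,\alpha,\beta)>0$ such that the $\alpha$-snowflake of $\ell_2^k$ admits a $(1+\ep)$-bilipschitz embedding into every $n$-dimensional normed space $X$ with $C_q(X)\le M$, whenever $k\le cn^\beta$.

In particular, if $\alpha<2/q$, then $k$ can be proportional to $n$.
\end{theorem}

The condition $\alpha\beta\le2/q$ is necessary for $X=\ell_q^n$; see Proposition \ref{P:Sharp}. We do not settle the case of equality. As $\alpha\to1$, the bound on $\beta$ tends to the exponent in Theorem \ref{T:FLM}.

If one disregards very small distances, a ball can be embedded with no change of its metric.

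\begin{theorem}\label{T:Ball}
For $2\le q<\infty$, $M\ge1$ and $\ep>0$ there is $c=c(q,M,\ep)>0$ with the following property. If $\dim X=n$, $C_q(X)\le M$ and $k\le cn$, then there is a continuous map $\Psi$ from the unit ball $B_2^k$ of $\ell_2^k$ into $X$ such that
\begin{equation}\label{E:Ball}
\big|\,\|\Psi x-\Psi y\|-|x-y|\,\big|\le\ep\qquad(x,y\in B_2^k).
\end{equation}
\end{theorem}

Both theorems have converses. For a Banach space $Y$ let $q_Y$ be the infimum of those $q$ for which $C_q(Y)<\infty$, with $q_Y=\infty$ if there are none.

\begin{corollary}\label{C:Char}
Let $Y$ be an infinite-dimensional Banach space.
\begin{enumerate}[{\rm (i)}]
\item We have $q_Y<\infty$ if and only if for every $\ep>0$ there is $c>0$ such that each finite-dimensional subspace $X\subset Y$ admits a continuous map $\Psi:B_2^k\to X$ satisfying \eqref{E:Ball} whenever $k\le c\dim X$.
\item The number $2/q_Y$ is the supremum of those $\alpha\in(0,1)$ for which there are $c,L>0$ such that each finite-dimensional subspace $X\subset Y$ contains an $L$-bilipschitz image of the $\alpha$-snowflake of $\ell_2^k$ whenever $k\le c\dim X$. Here $\sup\emptyset=0$.
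\end{enumerate}
\end{corollary}

They also yield dimension reduction into an arbitrary space of finite cotype.

\begin{corollary}\label{C:Finite}
Let $F\subset\ell_2$ have $N\ge2$ points, let $\ep>0$, and let $C_q(X)\le M$.
\begin{enumerate}[{\rm (i)}]
\item If $0<\alpha<2/q$ and $\dim X\ge C(q,M,\ep,\alpha)\ln N$, then the $\alpha$-snowflake of $F$ admits a $(1+\ep)$-bilipschitz embedding into $X$.
\item If the ratio of any two nonzero distances in $F$ is at most $A$, and $\dim X\ge C(q,M,\ep,A)\ln N$, then $F$ itself admits such an embedding.
\end{enumerate}
In particular, if $\dim X=n$, then $X$ contains $\lfloor e^{cn}\rfloor$ points with all mutual distances in $[1,1+\ep]$, where $c=c(q,M,\ep)>0$.
\end{corollary}

Let us place these statements among earlier results and open problems.
\medskip

By \cite{COO22}, locally finite subsets of $\ell_2$ embed $(1+\ep)$-bilipschitzly into all infinite-dimensional Banach spaces. The whole of $\ell_2$ embeds coarsely into every space of finite cotype with an unconditional basis \cite{Ost09}; the proof uses the maps between spheres constructed in \cite{OS94}. On the other hand, $\ell_2$ does not embed coarsely into the Tsirelson space \cite{BLS18}. This leaves the following question.

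\begin{problem}\label{P:Coarse}
Does $\ell_2$ embed coarsely into every infinite-dimensional Banach space of finite cotype?
\end{problem}

Theorem \ref{T:Main} proves a finite-dimensional counterpart, with no unconditionality assumption: $\ell_2^k$ embeds, with moduli independent of $k$, into every space of dimension $Ck$ whose cotype constant is at most $M$. We do not solve Problem \ref{P:Coarse} itself, nor the problem on isometric embeddings of finite sets \cite[Problem 1]{COO22}.
\medskip

Embeddings of snowflakes into finite-dimensional spaces go back to Assouad \cite{Ass83}. Almost isometric versions with Euclidean targets were obtained in \cite{BRS11,GK15}. The closest work to Theorem \ref{T:Main} is that of Naor and Ren \cite{NR26}. They found a threshold phenomenon for embeddings of Euclidean snowflakes into $\ell_p^n$ and proved a lower bound on the target dimension. Proposition \ref{P:Sharp} is a bound of this kind, and we claim no novelty for it. What is new in Theorem \ref{T:Main} is that the target is any space of cotype $q$, and that the distortion in this generality is $1+\ep$.

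The size of almost equilateral sets was studied by Arias-de-Reyna, Ball and Villa \cite{ABV98}. They show that the unit ball of any normed space contains exponentially many points at mutual distances at least $\sqrt2(1-\ep)$, a result first obtained by Bourgain. Corollary \ref{C:Finite} gives exponentially large almost equilateral sets under the assumption of finite cotype. For the dependence on $\ep$ in the linear theorem, see \cite{KM26}.

Altschuler and Tikhomirov \cite{AT26} recently proved Pisier's dichotomy: if an $n$-dimensional space with bounded cotype constant embeds linearly into $\ell_\infty^N$ with bounded distortion, then $\ln N\ge cn$. In view of Proposition \ref{P:Sharp}(ii), Theorem \ref{T:Main} strengthens this statement. Our proof borrows their central device. They build a zonotope inside a convex body one segment at a time and keep track of the Gaussian measure of its admissible centers, using the Pr\'ekopa--Leindler inequality and Pisier's regular ellipsoid. We run this construction with short segments, at every Euclidean scale, and add a duality step which converts its termination into an estimate for all short vectors of a slightly smaller body.
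\medskip

The proof has three parts.
\begin{itemize}
\item In Section \ref{S:Holder} we find a convex body of large Gaussian measure on which the norm is H\"older continuous (Theorem \ref{T:Holder}).
\item In Section \ref{S:Random} we compose a Gaussian matrix with the nearest point projection onto this body. The resulting map of a Euclidean sphere is concentrated in dimensions in which the matrix alone is not (Theorem \ref{T:Sphere}).
\item In Section \ref{S:Constr} we deduce Theorem \ref{T:Ball}, and we prove Theorem \ref{T:Main} by adding up such maps over all scales.
\end{itemize}
Section \ref{S:Sharp} contains the converse results. Unexplained notions can be found in \cite{AGM15,Mat02,Pis89b}.

\section{H\"older estimate on a set of large measure}\label{S:Holder}

Let $E$ be an $n$-dimensional Euclidean space with unit ball $B$. By the {\it normalized Gaussian vector} in $E$ we mean the centered Gaussian vector $G$ with covariance $I/n$, so that $\E|G|^2=1$. Its law is denoted by $\gamma$. A {\it body} is a compact convex set with nonempty interior which is symmetric about $0$. We write $\|\cdot\|_K$ for the norm with unit ball $K$, and $K^\circ$ for the polar of $K$.

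\begin{theorem}\label{T:Holder}
Let $2\le q<\infty$, $M\ge1$, $0<\theta<2/q$ and $\delta>0$. There is $C=C(q,M,\theta,\delta)$ with the following property. If $X=(E,\|\cdot\|)$ satisfies $C_q(X)\le M$ and $\E\|G\|\le1$, then there is a body $K\subset4B_X$ such that $\gamma(K)\ge\frac12e^{-\delta n}$ and
\[\|x\|\le C|x|^\theta\qquad(x\in K).\]
\end{theorem}

Here $B_X$ is the unit ball of $X$. For $\ell_q^n$ one can take $K$ to be a cube, and the estimate is H\"older's inequality.

We use four known facts. The first two follow from the Pr\'ekopa--Leindler inequality; see \cite{AGM15} for this inequality and for the third fact. The letter $\kappa\ge1$ stands for a fixed absolute constant.

\begin{enumerate}[{\bf (F1)}]
\item A finite measure $\mu$ on $E$ with an even log-concave density is log-concave. For every symmetric convex set $A$ it satisfies $\mu(A+z)\le\mu(A)$ for all $z$ (Anderson's inequality) and $\mu(\lambda A)\ge\lambda^n\mu(A)$ for $0<\lambda\le1$.

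\item Let $\me$ be a centered ellipsoid and let $\nu$ be a probability measure with density $\varphi(x)=e^{-a\|x\|_\me^2}h(x)$, where $h$ is log-concave. If $\|x-y\|_\me\ge s$ for all $x\in A_1$ and $y\in A_2$, then
\[\nu(A_1)\nu(A_2)\le e^{-as^2/2}.\]
Indeed, $\sqrt{\varphi(x)\varphi(y)}\le e^{-as^2/4}\varphi(\frac{x+y}2)$ for such $x,y$. For $\nu=\gamma$ and $\me=B$ the bound is $e^{-ns^2/4}$.

\item (Sudakov's inequality.) If $\E\|G\|\le1$ and $\rho>0$, then $B_X^\circ$ contains a Euclidean $\rho$-net of cardinality at most $\exp(\kappa n/\rho^2)$.

\item (Pisier \cite[Corollary 0.2]{Pis89a}.) For every body $K\subset E$ there is a centered ellipsoid $\me$ such that, for each $\lambda\ge\kappa$, the body $K$ is covered by at most $e^{\kappa n/\lambda}$ translates of $\lambda\me$, and $\me$ is covered by at most $e^{\kappa n/\lambda}$ translates of $\lambda K$.
\end{enumerate}

The next lemma passes from one Euclidean scale to a smaller one. Reducing the scale by a factor $r^{1/2}$ reduces the norm by a factor of order $r^{1/q}$. This is where the exponent $2/q$ comes from.

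\begin{lemma}\label{L:Step}
Let $X$ be as in Theorem \ref{T:Holder}. Let $K$ be a body, $r\in\mathbb N$, and $t,\omega,\Omega>0$. Put $\eta=(t/\omega)^{1/5}$, and assume that
\[\omega\ge18Mr^{-1/q}\Omega,\qquad n^{-1/10}\le\eta\le\frac1{\max\{r,144\kappa\}}.\]
If $\|x\|\le\Omega$ on $K\cap\sqrt r\,tB$, then there is a body $K'\subset K$ such that $\|x\|\le\omega$ on $K'\cap tB$ and
\[\gamma(K')\ge e^{-(2r+\kappa+1)\eta n}\gamma(K).\]
\end{lemma}

We first show that the lemma implies the theorem.

\begin{proof}[Proof of Theorem \ref{T:Holder}]
Since $\theta/2<1/q$, we can fix an integer $r\ge2$ with $18Mr^{-1/q}\le r^{-\theta/2}$. For $j\ge0$ put
\[t_j=t_0r^{-j/2},\qquad\omega_j=4r^{-j\theta/2},\qquad\eta_j=(t_j/\omega_j)^{1/5}.\]
As $\theta<1$, the numbers $\eta_j$ decrease geometrically. Choose $t_0=t_0(q,M,\theta,\delta)>0$ so small that
\[\eta_0\le\frac1{\max\{r,144\kappa\}},\qquad(2r+\kappa+1)\sum_{j\ge1}\eta_j\le\delta.\]

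Let $K_0=4B_X$. By Markov's inequality, $\gamma(K_0)\ge\frac12$. For $j=1,2,\dots$, as long as $\eta_j\ge n^{-1/10}$, apply Lemma \ref{L:Step} to $K_{j-1}$ with $(t,\omega,\Omega)=(t_j,\omega_j,\omega_{j-1})$. It gives $K_j\subset K_{j-1}$ such that $\|x\|\le\omega_j$ on $K_j\cap t_jB$. Let $K$ be the last body obtained. Then $\gamma(K)\ge\frac12e^{-\delta n}$.

For the remaining indices $j$ we have $t_j<n^{-1/2}\omega_j$. If $|e|=1$, then Jensen's inequality gives $1\ge\E\|\inn Ge e\|=\sqrt{2/(\pi n)}\,\|e\|$. Hence $\|x\|\le2\sqrt n\,t_j\le2\omega_j$ on $t_jB$ for these indices. Thus
\[\|x\|\le2\omega_j=8(t_j/t_0)^\theta\quad\text{on }K\cap t_jB,\text{ for every }j\ge0.\]
If $x\in K$ and $t_{j+1}<|x|\le t_j$, it follows that $\|x\|\le8(\sqrt r\,|x|/t_0)^\theta$. The same bound holds for $|x|>t_0$, since $K\subset4B_X$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Step}]
Note that $n\eta^{10}\ge1$, and so $n\eta\ge n\eta^9\ge1/\eta\ge144$. Put $\omega'=\omega/6$.

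Let $\me$ be the ellipsoid given by (F4) for $K$, and let
\[d\mu(x)=e^{-n\eta^3\|x\|_\me^2}\,d\gamma(x).\]
Cover $K$ by at most $e^{\kappa\eta n}$ translates of $\eta^{-1}\me$. Anderson's inequality for the restriction of $\gamma$ to $K$ gives $\gamma(K)\le e^{\kappa\eta n}\gamma(K\cap\eta^{-1}\me)$. Therefore
\begin{equation}\label{E:MuK}
\mu(K)\ge e^{-(\kappa+1)\eta n}\gamma(K).
\end{equation}

{\bf Step 1: a maximal sequence of short vectors.} Call a sequence $z_1,\dots,z_j$, where $0\le j\le r$, {\it admissible} if $|z_i|\le t$ and $\|z_i\|>\omega'$ for all $i$, and the symmetric convex set
\[Q=\Big\{y:\ y+\sum_{i\le j}\epsilon_iz_i\in(1+j\eta)K\ \text{ for all choices of signs}\Big\}\]
satisfies $\mu(Q)\ge e^{-j\eta n}\mu(K)$. The empty sequence is admissible.

No admissible sequence has length $r$. Indeed, for such a sequence $0\in Q$, so all the sums $\sum\epsilon_iz_i$ lie in $2K$. Also $\E|\sum\epsilon_iz_i|\le\sqrt r\,t$. The hypothesis on $K$ implies that $\|x\|\le\Omega\big(\|x\|_K+|x|/(\sqrt r\,t)\big)$ for all $x$. So \eqref{E:Cotype} would give
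\[r^{1/q}\omega'<M\,\E\Big\|\sum_{i\le r}\epsilon_iz_i\Big\|\le3M\Omega,\]
contrary to the assumption on $\omega$.

Fix an admissible sequence of maximal length $j<r$, together with its set $Q$. Define
\[Q^+=Q+\eta K,\qquad W(z)=(Q^++z)\cap(Q^+-z),\]
\[D=\{z:\ \mu(W(z))\ge e^{-\eta n}\mu(Q)\}.\]
The set $D$ is compact and symmetric. It is convex, because $\mu$ is log-concave and $W(\lambda z+(1-\lambda)z')\supset\lambda W(z)+(1-\lambda)W(z')$ for $0\le\lambda\le1$. It contains $\eta K$, because $W(z)\supset Q$ for $z\in\eta K$.

If $y\in W(z)$, then $y\pm z+\sum_{i\le j}\epsilon_iz_i\in(1+(j+1)\eta)K$ for all signs. Thus a vector $z\in D\cap tB$ with $\|z\|>\omega'$ would extend our sequence. By maximality,
\begin{equation}\label{E:Max}
D\cap tB\subset\omega'B_X.
\end{equation}

{\bf Step 2: tails of functionals from $D^\circ$.} Let $\nu(\cdot)=\mu(\,\cdot\,\cap Q)/\mu(Q)$. We claim that
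\begin{equation}\label{E:Tail}
\nu\{x:\ \inn gx\ge4\}\le4e^{-n\eta^9/2}\qquad(g\in D^\circ).
\end{equation}
Suppose that this fails for some $g$, and put
\[A=\{x\in Q:\ \inn gx\ge4\},\qquad A'=\{x\in Q:\ \inn gx\le0\}.\]
By symmetry, $\nu(A')\ge\frac12$. By (F2) with $a=n\eta^3$ and $s=\eta^3$, the set $A'\setminus(A+\eta^3\me)$ has $\nu$-measure less than $\frac14$. Hence $\nu(A'\cap(A+\eta^3\me))\ge\frac14$.

By (F4), the ellipsoid $\eta^3\me$ is covered by at most $e^{\kappa\eta^2n}$ sets of the form $-2z+\eta K$. For one of these vectors $z$, the set $S=A'\cap(A-2z+\eta K)$ satisfies
\[\nu(S)\ge\tfrac14e^{-\kappa\eta^2n}\ge e^{-\eta n}.\]
If $x\in S$, then both $x$ and $x+2z$ belong to $Q^+$. Thus $S\subset W(z)-z$. The set $W(z)$ is symmetric and convex, so (F1) gives
\[\mu(W(z))\ge\mu(S)\ge e^{-\eta n}\mu(Q).\]
Consequently $z\in D$, and $\inn g{2z}\le2$.

On the other hand, $S$ is nonempty, so $2z=x'-x+w$ for some $x'\in A$, $x\in A'$ and $w\in\eta K\subset D$. This gives $\inn g{2z}\ge4-0-1=3$. The contradiction proves \eqref{E:Tail}.
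\medskip

{\bf Step 3: the body $K'$.} Put $\rho=\omega'/t=1/(6\eta^5)$. Taking polars in \eqref{E:Max}, we get
\[B_X^\circ\subset\omega'D^\circ+\rho B.\]
By (F3), there is a $\rho$-net $T$ in $B_X^\circ$ with at most $\exp(36\kappa n\eta^{10})$ elements. For each $f\in T$ choose $g_f\in D^\circ$ with $|f-\omega'g_f|\le\rho$, and let
\[V=\{x:\ |\inn{g_f}x|\le4\ \text{ for all }f\in T\},\qquad K'=K\cap V.\]
Every element of $B_X^\circ$ is within distance $2\rho$ of some $\omega'g_f$. So, for $x\in V\cap tB$,
\[\|x\|\le4\omega'+2\rho t=\omega.\]

It remains to estimate the measure of $K'$. By \eqref{E:Tail} and the bound $\eta\le1/(144\kappa)$,
\[1-\nu(V)\le8\exp\big(36\kappa n\eta^{10}-n\eta^9/2\big)\le8e^{-n\eta^9/4}\le\tfrac12.\]
Averaging over the signs in the definition of $Q$ shows that $Q\subset(1+j\eta)K$. Hence $K'\supset(1+j\eta)^{-1}(Q\cap V)$. By (F1), and since $j\le r-1$,
\[\gamma(K')\ge\mu(K')\ge e^{-j\eta n}\cdot\tfrac12\mu(Q)\ge\tfrac12e^{-2j\eta n}\mu(K)\ge e^{-2r\eta n}\mu(K).\]
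Together with \eqref{E:MuK}, this proves the lemma.
\end{proof}

\section{Random maps of Euclidean spheres}\label{S:Random}

We shall use the Maurey--Pisier inequality \cite[Theorem 2.2]{Pis86}. It says that if $F:E\to E$ is Lipschitz and $G'$ is an independent copy of $G$, then for any norm on $E$,
\begin{equation}\label{E:MP}
\E\|F(G)-\E F(G)\|\le\frac\pi2\,\E\|DF(G)G'\|.
\end{equation}
We also use the fact that $\E\|SG\|\le t\,\E\|G\|$ for every operator $S$ on $E$ of Euclidean norm at most $t$. This follows from Jensen's inequality, since the covariance of $SG$ is dominated by that of $tG$.

Our first goal is a H\"older continuous map which is close to the identity on a typical Gaussian vector.

\begin{proposition}\label{P:Retr}
Let $2\le q<\infty$, $M\ge1$, $0<\theta<2/q$ and $\ep_0>0$. There are $C_0$ and $n_0$, depending only on these parameters, with the following property. Let $\dim X=n\ge n_0$ and $C_q(X)\le M$. Then there are a subspace $E\subset X$ of dimension $m\ge n/2$, a Euclidean norm on $E$ whose normalized Gaussian vector satisfies $\E\|G\|=1$, and an odd map $\Pi:E\to E$ such that, for all $x,y\in E$:
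\begin{enumerate}[{\bf (a)}]
\item $|\Pi x-\Pi y|\le|x-y|$ and $\|\Pi x\|\le4$;
\item $\|\Pi x-\Pi y\|\le C_0\,m^{(\tau-\theta)/2}|x-y|^\tau$ for every $\tau\in[\theta,1]$;
\item $\E\|G-\Pi G\|\le\ep_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lewis' theorem \cite[Theorem 3.1]{Pis89b} to the norm $u\mapsto\E\|uG_0\|$ on operators from $\ell_2^n$ to $X$, where $G_0$ is the normalized Gaussian vector in $\ell_2^n$. It gives an identification of $X$ with $\R^n$ for which $\E\|G_0\|=1$ and $\tr S\le n\,\E\|SG_0\|$ for every operator $S$.

Choose a maximal family of nonzero orthogonal projections $P_i$ with mutually orthogonal ranges such that
\[\E\|P_iG_0\|>M(2\rank P_i/n)^{1/q}.\]
The vectors $P_iG_0$ are independent and symmetric. By \eqref{E:Cotype} and Jensen's inequality,
\[\Big(\sum_i(\E\|P_iG_0\|)^q\Big)^{1/q}\le M\,\E\Big\|\sum_iP_iG_0\Big\|\le M.\]
Thus $\sum_i\rank P_i\le n/2$. Let $E$ be the orthogonal complement of the ranges of the $P_i$, and let $P_E$ be the orthogonal projection onto $E$. Then $m=\dim E\ge n/2$ and $a:=\E\|P_EG_0\|\ge m/n\ge\frac12$. Rescale the Euclidean norm of $E$ so that $G=P_EG_0/a$ is its normalized Gaussian vector. Then $\E\|G\|=1$, and the maximality of the family gives
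\begin{equation}\label{E:Proj}
\E\|PG\|\le4M(\rank P/m)^{1/q}
\end{equation}
for every orthogonal projection $P$ in $E$. Taking $P$ of rank one, we obtain
\begin{equation}\label{E:Lip}
\|x\|\le6Mm^{1/2-1/q}|x|\le6Mm^{(1-\theta)/2}|x|\qquad(x\in E).
\end{equation}
A symmetric operator $0\le S\le I$ on $E$ equals $\int_0^1P_\lambda\,d\lambda$, where $P_\lambda$ is its spectral projection for $(\lambda,1]$, and $\int_0^1\rank P_\lambda\,d\lambda=\tr S$. So \eqref{E:Proj} and the concavity of $s\mapsto s^{1/q}$ give
\begin{equation}\label{E:Trace}
\E\|SG\|\le4M(\tr S/m)^{1/q}.
\end{equation}

Apply Theorem \ref{T:Holder} to $E$, with $\delta>0$ to be chosen below. Let $\Pi$ be the Euclidean nearest point projection onto the resulting body $K$. It is odd and satisfies {\bf (a)}. Since $(\Pi x-\Pi y)/2\in K$, we have $\|\Pi x-\Pi y\|\le2C|x-y|^\theta$. This proves {\bf (b)} when $|x-y|\ge m^{-1/2}$, and \eqref{E:Lip} proves it when $|x-y|\le m^{-1/2}$. One can take $C_0=\max\{2C,6M\}$.

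To prove {\bf (c)}, consider the odd map $F(x)=x-\Pi x$. Both $F$ and $\Pi$ are gradients of convex functions, namely of $\frac12\dist(x,K)^2$ and of $\frac12|x|^2-\frac12\dist(x,K)^2$. Hence $DF$ is symmetric and $0\le DF\le I$ almost everywhere. By (F2),
\[\gamma\{x:\ \dist(x,K)\ge s\}\le2e^{\delta m-ms^2/4},\]
and so $\E|F(G)|^2\le4\delta+8/m$. Gaussian integration by parts gives
\[\frac1m\,\E\tr DF(G)=\E\inn G{F(G)}\le(4\delta+8/m)^{1/2}.\]
Now \eqref{E:MP} and \eqref{E:Trace} yield
\[\E\|F(G)\|\le2\pi M(4\delta+8/m)^{1/(2q)}.\]
This is at most $\ep_0$ if $\delta$ is small and $n_0$ is large.
\end{proof}

Keep the notation of Proposition \ref{P:Retr}. For $l\in\mathbb N$ define a random operator $\Gamma:\ell_2^l\to E$ by $\Gamma e_i=G_i$, where $G_1,\dots,G_l$ are independent copies of $G$. For a unit vector $u$, the vector $\Gamma u$ is distributed as $G$.

\begin{lemma}\label{L:Pair}
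Let $u,v\in S^{l-1}$, $t=|u-v|$, $\tau\in[\theta,1]$ and $s>0$. Then
\begin{equation}\label{E:Mean}
\E\|\Pi\Gamma u-\Pi\Gamma v\|\le\frac\pi2\,t,
\end{equation}
\begin{equation}\label{E:Dev}
\Prob\big\{\|\Pi\Gamma u-\Pi\Gamma v\|>\pi t+2C_0m^{(\tau-\theta)/2}(ts)^\tau\big\}\le2e^{-ms^2/4}.
\end{equation}
\end{lemma}

\begin{proof}
The vectors $u+v$ and $u-v$ are orthogonal. So the pair $(\Gamma u,\Gamma v)$ is distributed as $(aG+\frac t2G',\,aG-\frac t2G')$, where $a=|u+v|/2$. Condition on $G$. The map
\[F(y)=\Pi\big(aG+\tfrac t2y\big)-\Pi\big(aG-\tfrac t2y\big)\]
is odd and $t$-Lipschitz for the Euclidean norm. By \eqref{E:MP}, $\int\|F\|\,d\gamma\le\frac\pi2t$, which gives \eqref{E:Mean}. It follows that $\gamma\{\|F\|\le\pi t\}\ge\frac12$. By {\bf (b)},
\[\|F(y)-F(y')\|\le2C_0m^{(\tau-\theta)/2}(t|y-y'|)^\tau.\]
Hence \eqref{E:Dev} follows from (F2).
\end{proof}

\begin{theorem}\label{T:Sphere}
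Let $\theta\le\tau<1$ and $0<\alpha'<\tau$. There is $C_1=C_1(C_0,\tau,\alpha')$ with the following property. For every $J\in\mathbb N$ and $\xi>0$ there is $c_1=c_1(C_0,\theta,\tau,\alpha',J,\xi)>0$ such that, whenever $1\le l\le c_1m^{\theta/\tau}$, some map $\psi:S^{l-1}\to E$ satisfies
\begin{equation}\label{E:PsiHolder}
\|\psi(u)\|\le4,\qquad\|\psi(u)-\psi(v)\|\le C_1|u-v|^{\alpha'}
\end{equation}
for all $u,v\in S^{l-1}$, and
\begin{equation}\label{E:PsiConc}
\bigg|\,\Big\|\sum_{j=1}^Ja_j\psi(u_j)\Big\|-\E\Big\|\sum_{j=1}^Ja_j\Pi\Gamma u_j\Big\|\,\bigg|\le\xi\sum_{j=1}^J|a_j|
\end{equation}
for all $u_1,\dots,u_J\in S^{l-1}$ and $a_1,\dots,a_J\in\R$.
\end{theorem}

It will matter that $C_1$ does not depend on $J$ and $\xi$.

\begin{proof}
We show that $\psi=\Pi\circ\Gamma$ works with positive probability. We may assume that $c_1\le1$.
\medskip

{\bf Step 1: the H\"older bound.} For $i\ge0$ let $\mathcal N_i$ be a $2^{-i}$-net in $S^{l-1}$ with at most $2^{(i+2)l}$ points. Consider the pairs $u,v\in\mathcal N_i\cup\mathcal N_{i+1}$ with $|u-v|\le4\cdot2^{-i}$. There are at most $2^{(2i+8)l}$ of them. Apply \eqref{E:Dev} to each of these pairs with $s=(40(i+1)l/m)^{1/2}$. Since $l^\tau\le m^\theta$, we have
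\[m^{(\tau-\theta)/2}s^\tau\le(40(i+1))^{1/2}.\]
The probability that at least one of the exceptional events occurs is at most
\[\sum_{i\ge0}2\cdot2^{(2i+8)l}e^{-10(i+1)l}<\tfrac14.\]
Outside these events, and because $\alpha'<\tau$, all the pairs at level $i$ satisfy $\|\psi(u)-\psi(v)\|\le C'2^{-i\alpha'}$, where $C'=C'(C_0,\tau,\alpha')$.

Now let $u\ne v$ be arbitrary unit vectors. Choose $i\ge0$ with $2^{-i}<|u-v|\le2^{1-i}$, and let $u^{(p)},v^{(p)}$ be their nearest points in $\mathcal N_p$. The pair $(u^{(i)},v^{(i)})$ was considered at level $i$. The pairs $(u^{(p)},u^{(p+1)})$ and $(v^{(p)},v^{(p+1)})$ were considered at level $p$. As $\psi$ is continuous,
\[\|\psi(u)-\psi(v)\|\le3C'\sum_{p\ge i}2^{-p\alpha'}\le C_1|u-v|^{\alpha'}.\]
Thus \eqref{E:PsiHolder} holds with probability greater than $\frac34$.
\medskip

{\bf Step 2: concentration.} By homogeneity we may assume that $\sum|a_j|\le1$. Fix the $a_j$ and the $u_j$, and regard $H=\|\sum a_j\Pi\Gamma u_j\|$ as a function of $(G_1,\dots,G_l)\in E^l$. It takes values in $[0,4]$. By {\bf (b)}, it is H\"older continuous of order $\theta$, with constant $C_0$, for the Euclidean norm of $E^l$.

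Define $s$ by $C_0s^\theta=\xi/8$. By (F2) in $E^l$, the function $H$ is within $\xi/8$ of its median outside a set of probability $4e^{-ms^2/4}$. If $c_1$ is small, then $m\ge1/c_1$ is large, and so the mean of $H$ is within $\xi/4$ of the median. Therefore
\begin{equation}\label{E:OnePoint}
\Prob\{|H-\E H|>\xi/2\}\le4e^{-ms^2/4}.
\end{equation}

Choose $\zeta\in(0,1)$ with $10\zeta+C_1\zeta^{\alpha'}\le\xi/2$. Let $(a_j)$ run through a $\zeta$-net of the unit ball of $\ell_1^J$, and let each $u_j$ run through a $\zeta$-net of $S^{l-1}$. The nets can be chosen so that there are at most $(3/\zeta)^{2Jl}$ possibilities. Since $l\le c_1m$, for small $c_1$ the estimate \eqref{E:OnePoint} shows that, with probability greater than $\frac34$, we have $|H-\E H|\le\xi/2$ for all of them.

Fix a realization for which both this event and \eqref{E:PsiHolder} hold. Replacing arbitrary $(a_j)$ and $(u_j)$ by the nearest points of the nets changes $H$ by at most $4\zeta+C_1\zeta^{\alpha'}$. By \eqref{E:Mean}, it changes $\E H$ by at most $6\zeta$. This proves \eqref{E:PsiConc}.
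\end{proof}

\section{Construction of the embeddings}\label{S:Constr}

In the proofs of both theorems we take $c$ so small that the existence of an integer $k\ge1$ in the stated range forces $n\ge n_0$.

\begin{proof}[Proof of Theorem \ref{T:Ball}]
Apply Proposition \ref{P:Retr} with $\theta=1/q$ and $\ep_0=\ep/4$. Then apply Theorem \ref{T:Sphere} with $\tau=\theta$, $\alpha'=\theta/2$, $J=2$, $\xi=\ep/4$ and $l=k$. This is possible if $c\le c_1/2$. Put $\Psi0=0$ and $\Psi x=|x|\,\psi(x/|x|)$ for $x\ne0$. The map $\Psi$ is continuous.

Let $x=au$ and $y=bv$, where $u,v$ are unit vectors and $a,b\in[0,1]$. By \eqref{E:PsiConc}, the number $\|\Psi x-\Psi y\|$ differs from $\E\|a\Pi\Gamma u-b\Pi\Gamma v\|$ by at most $\ep/2$. By {\bf (c)}, this expectation differs from $\E\|\Gamma(x-y)\|=|x-y|$ by at most $\ep/2$.
\end{proof}

For Theorem \ref{T:Main} we need to wrap $\R^k$ into a sphere of comparable dimension. The following construction by random frequencies is known; compare \cite{RR07,BRS11}. Put $h(s)=e^{-s^2/2}$.

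\begin{lemma}\label{L:Wrap}
For $R\ge1$ and $\zeta\in(0,1)$ there is $b\in\mathbb N$ such that, for every $k$, some $3$-Lipschitz map $v:\ell_2^k\to S^{2bk-1}$ satisfies
\[|\inn{v(x)}{v(y)}-h(|x-y|)|\le\zeta\quad\text{whenever }|x-y|\le R.\]
\end{lemma}

\begin{proof}
Let $N=bk$, let $g_1,\dots,g_N$ be independent Gaussian vectors in $\R^k$ with covariance $I$, and put
\[v(x)=N^{-1/2}\big(\cos\inn{g_i}x,\ \sin\inn{g_i}x\big)_{i=1}^N.\]
Then $\inn{v(x)}{v(y)}=h_N(x-y)$, where $h_N(z)=\frac1N\sum_i\cos\inn{g_i}z$ has mean $h(|z|)$. With probability at least $1-e^{-N/2}$, the matrix with rows $g_i$ has norm at most $3\sqrt N$. In that case $v$ and $h_N$ are $3$-Lipschitz.

Take a $(\zeta/8)$-net in $RB_2^k$ with at most $(17R/\zeta)^k$ points. By Hoeffding's inequality, $|h_N(z)-h(|z|)|\le\zeta/2$ on this net outside an event of probability $2(17R/\zeta)^ke^{-N\zeta^2/8}$. For large $b=b(R,\zeta)$, both conclusions hold with positive probability. As $h$ is $1$-Lipschitz, the lemma follows.
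\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
We may assume that $\ep<1/20$, and it is enough to obtain distortion $(1+16\ep)/(1-17\ep)$. Choose $\alpha<\alpha'<\tau<1$ such that $\theta:=\beta\tau<2/q$. Then $\theta\le\tau$ and $\theta/\tau=\beta$. Apply Proposition \ref{P:Retr} with this $\theta$ and with $\ep_0=\frac14$. This fixes $E$, $\Pi$, $C_0$, and the constant $C_1$ of Theorem \ref{T:Sphere}.

We first describe a random model whose mean distances are almost proportional to $|x-y|^\alpha$. Then we realize these mean distances by a single map.
\medskip

{\bf Step 1: the model.} Choose $\lambda\in(1,2)$ so close to $1$ that
\begin{equation}\label{E:Lambda}
\lambda^{-\alpha}\big(1-(\lambda-1)^\alpha\big)\ge1-\ep.
\end{equation}
Let $G_j,G_j'$, $j\in\mathbb Z$, be independent copies of $G$. For $\varrho\in[-1,1]$ and $d\ge0$ put
\[Y_j(\varrho)=\Pi G_j-\Pi\big(\varrho G_j+\sqrt{1-\varrho^2}\,G_j'\big),\]
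\[\Delta(d)=\E\Big\|\sum_{j\in\mathbb Z}\lambda^{\alpha j}\,Y_j\big(h(d/\lambda^j)\big)\Big\|.\]
Let $C_2=8+3C_1$. Since $2-2h(s)\le s^2$, property {\bf (a)} and \eqref{E:Mean} give
\begin{equation}\label{E:YBound}
\E\|Y_j(h(s))\|\le C_2\min\{1,s^{\alpha'}\}.
\end{equation}
As $0<\alpha<\alpha'$, the series converges absolutely in mean, and
\[\Lambda:=\sup_{d>0}\Delta(d)/d^\alpha<\infty.\]
The summands are independent, and they have mean zero because $\Pi$ is odd. By Jensen's inequality and {\bf (c)},
\[\Delta(2)\ge\E\|Y_0(h(2))\|\ge\sqrt{2-2e^{-2}}-\tfrac12>\tfrac12.\]
Hence $\Lambda\ge\frac14$.

A shift of the summation index shows that $\Delta(\lambda d)=\lambda^\alpha\Delta(d)$. Next, the function $h$ is positive definite on $\R$. So there are independent stationary centered Gaussian processes $(Z_j(s))_{s\in\R}$ in $E$ for which the covariance of $Z_j(s)$ and $Z_j(s')$ is $h(s-s')I/m$. If
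\[Z(s)=\sum_{j\in\mathbb Z}\lambda^{\alpha j}\big(\Pi Z_j(s/\lambda^j)-\Pi Z_j(0)\big),\]
then $\E\|Z(s)-Z(s')\|=\Delta(|s-s'|)$. By the triangle inequality, for $d,d'\in[1,\lambda]$,
\[|\Delta(d)-\Delta(d')|\le\Delta(|d-d'|)\le\Lambda(\lambda-1)^\alpha.\]
The scaling relation implies that $\sup_{[1,\lambda]}\Delta\ge\Lambda$. Therefore $\Delta\ge\Lambda(1-(\lambda-1)^\alpha)$ on $[1,\lambda]$. Using \eqref{E:Lambda} and the scaling relation again, we get
\begin{equation}\label{E:Model}
(1-\ep)\Lambda d^\alpha\le\Delta(d)\le\Lambda d^\alpha\qquad(d>0).
\end{equation}

{\bf Step 2: the map.} Choose $R>1$ so large that
\begin{equation}\label{E:R}
C_2\left(\frac{R^{-\alpha}}{1-\lambda^{-\alpha}}+\frac{R^{\alpha-\alpha'}}{1-\lambda^{\alpha-\alpha'}}\right)\le\ep,
\end{equation}
and put
\[J=\lceil2\log_\lambda R\rceil+1,\qquad\xi=\frac\ep{2JR},\qquad\zeta=\Big(\frac\ep{3JR}\Big)^2.\]
Let $b$ and $v$ be given by Lemma \ref{L:Wrap} for these $R$ and $\zeta$, and let $l=2bJk$. The numbers $b$, $J$ and $\xi$ depend only on $q,M,\ep,\alpha,\beta$. So, if $k\le cn^\beta$ with $c$ small enough, Theorem \ref{T:Sphere} gives a map $\psi:S^{l-1}\to E$ which satisfies \eqref{E:PsiHolder}, and also \eqref{E:PsiConc} for sums of at most $2J$ terms.

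Following Assouad \cite{Ass83}, we split $\R^l$ into $J$ orthogonal blocks of dimension $2bk$ and use them periodically. For $j\in\mathbb Z$ let $u_j(x)\in S^{l-1}$ be the vector $v(x/\lambda^j)$ placed in the block with number $j\bmod J$. Define
\[\Phi x=\sum_{j\in\mathbb Z}\lambda^{\alpha j}\big(\psi(u_j(x))-\psi(u_j(0))\big)\qquad(x\in\R^k).\]
The series converges absolutely by \eqref{E:WBound} below.
\medskip

{\bf Step 3: the distances.} Fix $x\ne y$, and put
\[d=|x-y|,\qquad s_j=d/\lambda^j,\qquad w_j=\psi(u_j(x))-\psi(u_j(y)).\]
Then $\Phi x-\Phi y=\sum_j\lambda^{\alpha j}w_j$ and $\lambda^{\alpha j}=d^\alpha s_j^{-\alpha}$. Since $v$ is $3$-Lipschitz, \eqref{E:PsiHolder} gives
\begin{equation}\label{E:WBound}
\|w_j\|\le C_2\min\{1,s_j^{\alpha'}\}.
\end{equation}
The set $I=\{j:\ 1/R\le s_j\le R\}$ consists of at most $J$ consecutive integers, and
\[\sum_{j\in I}\lambda^{\alpha j}\le JR\,d^\alpha.\]
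We pass from $\|\Phi x-\Phi y\|$ to $\Delta(d)$ by four replacements, each with an error of at most $\ep d^\alpha$.

\begin{enumerate}[{\rm (i)}]
\item By \eqref{E:WBound} and \eqref{E:R}, we may drop the terms with $j\notin I$.

\item Different indices $j\in I$ use different blocks. Hence the pairs $(\Gamma u_j(x),\Gamma u_j(y))$, $j\in I$, are independent. By \eqref{E:PsiConc} and the choice of $\xi$, we may replace $\|\sum_{j\in I}\lambda^{\alpha j}w_j\|$ by
\[\E\Big\|\sum_{j\in I}\lambda^{\alpha j}Y_j(\varrho_j)\Big\|,\qquad\text{where }\varrho_j=\inn{u_j(x)}{u_j(y)}.\]

\item By Lemma \ref{L:Wrap}, $|\varrho_j-h(s_j)|\le\zeta$ for $j\in I$. If $|\varrho-\varrho'|\le\zeta$, then the unit vectors $(\varrho,\sqrt{1-\varrho^2})$ and $(\varrho',\sqrt{1-\varrho'^2})$ are at distance at most $\sqrt{3\zeta}$. So \eqref{E:Mean} gives $\E\|Y_j(\varrho)-Y_j(\varrho')\|\le3\sqrt\zeta$. By the choice of $\zeta$, we may replace all the $\varrho_j$ by $h(s_j)$.

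\item By \eqref{E:YBound} and \eqref{E:R}, we may restore the terms with $j\notin I$ in the series defining $\Delta(d)$.
\end{enumerate}

Thus $\big|\|\Phi x-\Phi y\|-\Delta(d)\big|\le4\ep d^\alpha\le16\ep\Lambda d^\alpha$. Together with \eqref{E:Model}, this gives
\[(1-17\ep)\Lambda|x-y|^\alpha\le\|\Phi x-\Phi y\|\le(1+16\ep)\Lambda|x-y|^\alpha.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Finite}]
Let $\ep'\in(0,1)$ be small in terms of $\ep$. By the Johnson--Lindenstrauss lemma \cite{JL84}, the set $F$ has a $(1+\ep')$-bilipschitz image in $\ell_2^k$ with $k\le C(\ep')\ln N$. For (i), compose this embedding with the one given by Theorem \ref{T:Main} for $\beta=1$. For (ii), translate and rescale the image so that it lies in $B_2^k$ and its nonzero distances are at least $1/(2A)$. Then apply Theorem \ref{T:Ball} with error $\ep'/(2A)$. The last assertion is the case of a regular simplex.
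\end{proof}

\section{Sharpness of the dimension estimates}\label{S:Sharp}

The obstructions come from concentration of measure applied to each coordinate separately. For snowflakes in $\ell_q^n$, compare \cite{NR26}.

\begin{proposition}\label{P:Sharp}
Let $0<\alpha<1$ and $2\le q<\infty$.
\begin{enumerate}[{\rm (i)}]
\item If the $\alpha$-snowflake of $\ell_2^k$ admits an $L$-bilipschitz embedding into $\ell_q^n$, then $k\le C(q,\alpha,L)\,n^{2/(\alpha q)}$.
\item Let $a,s>0$ and let $\Phi:S^{k-1}\to\ell_\infty^n$ be continuous. Suppose that $\|\Phi u-\Phi v\|\le a$ whenever $|u-v|\le s$, and that $\|\Phi u-\Phi(-u)\|>2a$ for all $u$. Then $n\ge\frac18e^{ks^2/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma$ be the uniform probability measure on $S^{k-1}$. Suppose that a continuous function $f$ satisfies $|f(u)-f(v)|\le a$ for $|u-v|\le s$, and let $m_f$ be its median. By L\'evy's inequality \cite[Theorem 14.1.1]{Mat02},
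\begin{equation}\label{E:Levy}
\sigma\{|f-m_f|>a\}\le4e^{-ks^2/2}.
\end{equation}

(i) Normalize the embedding $\Phi$ so that $L^{-1}|x-y|^\alpha\le\|\Phi x-\Phi y\|_q\le|x-y|^\alpha$. Each coordinate $f$ of $\Phi$ satisfies \eqref{E:Levy} with $a=s^\alpha$, for every $s>0$. Integration gives $\int|f-m_f|^q\,d\sigma\le C(q,\alpha)k^{-\alpha q/2}$. Therefore
\[2^{\alpha q}L^{-q}\le\int\|\Phi u-\Phi(-u)\|_q^q\,d\sigma(u)\le2^qC(q,\alpha)\,nk^{-\alpha q/2}.\]

(ii) If $8ne^{-ks^2/2}<1$, then by \eqref{E:Levy} there is $u$ such that, at both $u$ and $-u$, every coordinate of $\Phi$ is within $a$ of its median. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Char}]
If $q_Y<\infty$, then Theorem \ref{T:Ball} gives the property in (i). Theorem \ref{T:Main}, applied with $q_Y<q<2/\alpha$, shows that every $\alpha<2/q_Y$ has the property in (ii).

For the converse statements we use the Maurey--Pisier theorem \cite{MP76}: for every $n$, the space $Y$ contains a subspace which is $2$-isomorphic to $\ell_{q_Y}^n$. If $q_Y=\infty$, the same is true for $\ell_q^n$ with any $q$.

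Suppose that $q_Y=\infty$. Take a subspace $X\subset Y$ and an isomorphism $U:X\to\ell_\infty^n$ with $\frac12\|x\|\le\|Ux\|\le\|x\|$. If a continuous map $\Psi:B_2^k\to X$ satisfies \eqref{E:Ball} with $\ep=\frac18$, then Proposition \ref{P:Sharp}(ii) applies to $U\Psi$ with $s=\frac18$ and $a=\frac14$. It gives $k\le128\ln(8n)$. So the property in (i) fails.

Finally, let $2/q_Y<\alpha<1$. Then $Y$ contains $2$-isomorphic copies of all the spaces $\ell_q^n$ for some finite $q>2/\alpha$. By Proposition \ref{P:Sharp}(i), such a copy can contain an $L$-bilipschitz image of the $\alpha$-snowflake of $\ell_2^k$ only if $k\le Cn^{2/(\alpha q)}=o(n)$. So $\alpha$ does not have the property in (ii).
\end{proof}

\end{document}
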